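\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\Cart}{\mathcal C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\GL}{GL}

\newcounter{ctr}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[ctr]{Theorem}
\newtheorem{proposition}[ctr]{Proposition}
\newtheorem{lemma}[ctr]{Lemma}
\newtheorem{corollary}[ctr]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[ctr]{Definition}
\newtheorem{remark}[ctr]{Remark}
\newtheorem{para}[ctr]{}
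\newtheorem{construction}[ctr]{Construction}
\newtheorem{situation}[ctr]{Situation}
\numberwithin{ctr}{subsection}
\numberwithin{equation}{ctr}

\title{Cohen--Lenstra heuristics at the characteristic\\ for hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $p$-part of the class group of a curve in characteristic $p$ is governed by Witt vector cohomology, and Cais, Ellenberg and Zureick-Brown asked whether this cohomology behaves like a random Dieudonn\'e module. We answer the corresponding question for smooth hypersurfaces of degree $n+1+e$ in $\PP^n$, over any fixed finite field, with $e$ fixed and $n\to\infty$. For $e\ge1$, the group $H^n_{\et}(X,\Z_p)$ has the Cohen--Lenstra distribution unless $p=2$ and $e$ is even, in which case it does not. We also find the distribution of the $a$-number. For $e<p$ we prove that the entire Artin--Mazur formal group is equidistributed. In particular, heights of Calabi--Yau hypersurfaces are geometrically distributed, and every finite height occurs over every finite field.
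\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The classical Cohen--Lenstra heuristics}

For a prime $\ell$, the Cohen--Lenstra distribution (\cite{CL}) gives a finite abelian $\ell$-group $G$ the probability
$$
\mu_\ell(G)=\frac1{|\Aut G|}\prod_{i\ge1}(1-\ell^{-i}).
$$
It was introduced as a model for class groups of imaginary quadratic fields. For a curve over a finite field $k=\F_q$ of characteristic $p\ne\ell$, the $\ell$-part of the class group is the cokernel of Frobenius minus the identity on a Tate module. Friedman and Washington (\cite{FW}) showed that replacing Frobenius by a large random matrix produces $\mu_\ell$.

Much of this picture is now proved for hyperelliptic curves, with $\ell$ odd and prime to $q(q-1)$. Ellenberg, Venkatesh and Westerland (\cite{EVW}) obtain $\mu_\ell$ when first the genus and then $q$ tend to infinity. Landesman and Levy (\cite{LL}) compute each moment once $q$ is large in terms of that moment. Both works rely on Hurwitz spaces of tame covers, and neither applies when $\ell=p$.

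\subsection{The heuristics at the characteristic}

At $\ell=p$, Dieudonn\'e modules take the place of Tate modules. Cais, Ellenberg and Zureick-Brown (\cite{CEZB}) defined random Dieudonn\'e modules, showed that they again lead to $\mu_p$, and asked whether natural families follow this model. One of their test cases was the family of smooth plane curves. Proportions of ordinary curves and $a$-numbers have since been computed in some special families (\cite{sankar}, \cite{GTW}).

The invariants of a plane curve that enter this question are defined for every hypersurface.

\begin{mydef}
Let $X\subset\PP^n_k$ be a smooth hypersurface. Put
$$
M(X)=H^{n-1}(X,W\mathcal O_X),\qquad A(X)=H^n_{\et}(X,\Z_p).
$$
The \emph{$a$-number} $a(X)$ is the dimension of the kernel of Frobenius on $H^{n-1}(X,\mathcal O_X)$. The \emph{$p$-corank} is the dimension of the largest subspace on which Frobenius is nilpotent.
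\end{mydef}

Here $M(X)$ is the Cartier module of the Artin--Mazur formal group of $X$. The group $A(X)$ is taken over $k$ itself, and it is the cokernel of $F-1$ on $M(X)$. For $n=2$ it is the Pontryagin dual of the $p$-part of the class group.

The generic hypersurface is ordinary (\cite{koblitz} for Hasse--Witt matrices, \cite{illusie} in general). This controls the $a$-number and the $p$-corank when $q\to\infty$ with the degree and dimension fixed. The heuristics concern the opposite situation, in which $k$ is fixed and $\dim H^{n-1}(X,\mathcal O_X)$ grows. We know of no earlier determination of the distribution of $A(X)$ in any such limit.

\subsection{Summary of main results}

Fix $k=\F_q$ and an integer $e\ge0$. Choose $f$ uniformly among the forms of degree $d=n+1+e$ in $k[x_0,\dots,x_n]$ which define a smooth hypersurface $X$. Thus $\omega_X=\mathcal O_X(e)$, and $H^{n-1}(X,\mathcal O_X)$ has dimension $g=\binom{n+e}{e}$. Write $\eta_m=\prod_{i=1}^m(1-q^{-i})$ for $0\le m\le\infty$.

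\begin{theorem}\label{thm:CL}
(See \textsection\ref{sec:CL}.) Let $e\ge1$. If $p$ is odd or $e$ is odd, then for every finite abelian $p$-group $G$,
$$
\lim_{n\to\infty}\Prob\bigl(A(X)\simeq G\bigr)=\frac1{|\Aut G|}\prod_{i\ge1}(1-p^{-i}).
$$
If $p=2$ and $e$ is even, then $\Prob(A(X)=0)\to0$, so this formula fails.
\end{theorem}

The exception extends a phenomenon found in \cite{CEZB}: in characteristic $2$, almost all smooth plane curves of odd degree have even class number. There is no exception for the $a$-number.

\begin{theorem}\label{thm:a}
(See \textsection\ref{sec:a}.) Let $e\ge1$. For every $m\ge0$,
$$
\lim_{n\to\infty}\Prob\bigl(a(X)=m\bigr)=q^{-m^2}\,\eta_\infty/\eta_m^2.
$$
\end{theorem}

This is the corank distribution of a large square matrix. The model for curves has an additional symmetry coming from the polarization, which $M(X)$ lacks in higher dimension.

When $e<p$ we can describe all of $M(X)$. The equation $f$ provides a $V$-basis $(\gamma_u)$ of this module (Construction \ref{con:constants}). The module is then determined by the matrices $\bar c_1,\bar c_2,\ldots\in M_g(k)$ for which
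$$
F\gamma_u=\sum_{s\ge1}\sum_vV^{s-1}[\bar c_s(v,u)]\gamma_v.
$$
Every sequence of matrices defines a Cartier module, so a random Cartier module is obtained by choosing them independently and uniformly.

\begin{theorem}\label{thm:equi}
(See \textsection\ref{sec:equi}.) Let $0\le e<p$ and $r\ge1$. The total variation distance between the distribution of $(\bar c_1,\dots,\bar c_r)$ and the uniform distribution on $M_g(k)^r$ tends to $0$ as $n\to\infty$.
\end{theorem}

The bound $e<p$ is sharp (Remark \ref{rmk:sharp}).

\begin{corollary}\label{cor:heights}
(See \textsection\ref{sec:equi}.)
\begin{enumerate}
\item If $1\le e<p$, then the probability that $X$ has $p$-corank $m$ tends to $q^{-m}\eta_\infty/\eta_m$.
\item If $e=0$, then the probability that the Calabi--Yau variety $X$ has Artin--Mazur height $h$ tends to $(q-1)q^{-h}$, for every integer $h\ge1$.
\end{enumerate}
\end{corollary}

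Thus each finite height is attained by smooth Calabi--Yau hypersurfaces over $\F_p$ in every sufficiently large dimension. Kawakami, Takamatsu and Yoshikawa (\cite{KTY}) had constructed Calabi--Yau varieties of arbitrarily large height over $\F_2$.

To condition on smoothness, we need a version of Poonen's Bertini theorem (\cite{poonen}) in which the dimension is as large as the degree.

\begin{theorem}\label{thm:bertini}
(See Proposition \ref{prop:sieve}.) As $n\to\infty$, with any choice of degrees $d\ge n+1$, the proportion of forms of degree $d$ which define a smooth hypersurface in $\PP^n_k$ tends to $\eta_\infty$.
\end{theorem}

\subsection{New ingredients}

The entries of $\bar c_s$ are polynomials of degree $p^s-1$ in the coefficients of $f$. For fixed $q$, the estimates coming from the Weil conjectures say nothing about their joint distribution. Our main step is to find sets of coefficients, exponentially large in $n$, on which a given linear combination of entries becomes a sum of products in disjoint variables, up to terms that omit one of the sets. Such a sum is the generalized inner product of Babai, Nisan and Szegedy (\cite{BNS}), and their Cauchy--Schwarz argument then gives a doubly exponential bound for the relevant character sums.

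The second ingredient concerns singular points of large degree. Poonen's bound for these is trivial when $d$ is comparable to $n$. We sort closed points by their Hilbert functions. His argument handles those with large Hilbert function, and a linear analogue of Kneser's theorem (\cite{HLX}) confines the remaining troublesome points to small linear subspaces.

\subsection{Outline}

Section \ref{ch:prelim} expresses $M(X)$ and $A(X)$ in terms of coefficients of powers of $f$. Section \ref{ch:sums} proves the character sum estimate, for forms which are required to be singular at a bounded set of points. Section \ref{ch:sieve} shows that any limit law valid for these spaces of forms is also valid for smooth forms. We combine these results in section \ref{ch:main}.

\subsection{Future directions}

Our method needs $n\to\infty$. It does not settle the original question of \cite{CEZB} for plane curves, or its analogue in any fixed dimension, where $f$ has far fewer coefficients than the Hasse--Witt matrix has entries. We also leave open the distribution of $A(X)$ when $p=2$ and $e$ is even, and the distribution of the groups $H^{n-1-i}(X,W\Omega^i_X)$ for $i>0$.

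\subsection{Notation}

\begin{para}
We write $W=W(k)$, with Frobenius $\sigma$ and Teichm\"uller map $a\mapsto[a]$. Let $\mathbf e\colon W[1/p]\to\mathbb C^\times$ be the composite of the trace to $\mathbb Q_p$ with $\exp(2\pi i\,\cdot)\colon\mathbb Q_p/\Z_p\to\mathbb C^\times$. It is trivial on $W$, and $\psi(a)=\mathbf e([a]/p)$ is a nontrivial character of $k$.

We assume $n\ge3$. The space of forms of degree $j$ in $x_0,\dots,x_n$ is $S_j$, and we write $f=\sum a_wx^w$. Exponent vectors are ordered coordinatewise, $|w|$ is the sum of the coordinates, and $\one=(1,\dots,1)$. All limits are taken as $n\to\infty$, and implied constants may depend on every parameter that has been fixed.
\end{para}

\begin{para}\label{para:free}
Let $U$ be the set of $u\in\Z^{n+1}$ with $u\ge\one$ and $|u|=d$. It has $g=O(n^e)$ elements, and each of them has at most $e$ coordinates different from $1$. We call $v\in U$ \emph{free} if $v\le p\one$. If $e<p$, every element is free.

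If $v$ is free, $u\in U$ and $s\ge1$, then $p^su-v\ge0$. Moreover, no other pair in $U\times U$ gives the same vector. Indeed, $p^su'-v'=p^su-v$ forces $v'\equiv v\pmod p$, hence $v'\ge v$, and $|v'|=|v|$.
\end{para}

\begin{situation}\label{sit:Z}
Let $Z=Z_n$ be a finite set of closed points of $\PP^n_k$, possibly empty, whose total degree is bounded independently of $n$. Let $S_d(Z)\subset S_d$ be the space of forms vanishing to order at least two at each point of $Z$. We write $\Prob_Z$ and $\E_Z$ for probability and expectation when $f$ is uniform in $S_d(Z)$.

For large $n$, the codimension of $S_d(Z)$ is $(n+1)\deg Z$. To see this, work over $\bar k$ and isolate one point by a product of squares of linear forms vanishing at the others.
\end{situation}

\section{Preliminaries}\label{ch:prelim}

\subsection{The Cartier module of a hypersurface}

\begin{para}
For $f\in S_d$, put $\tilde f=\sum[a_w]x^w$. For $s\ge0$, let $\beta_s\in M_g(W)$ be the matrix, indexed by $U$, with entries
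$$
\beta_s(v,u)=\text{the coefficient of }x^{p^su-v}\text{ in }\tilde f^{\,p^s-1}.
$$
In particular $\beta_0$ is the identity. We use the following two published results.
\end{para}

\begin{theorem}\label{thm:stienstra}
(\cite[Theorem 1]{stienstra}, \cite[II.4]{AM}) Let $f\ne0$, and let $\tilde X\subset\PP^n_W$ be the hypersurface defined by $\tilde f$. Then $H^{n-1}(\tilde X,\widehat{\mathbb G}_m)$ is a smooth formal group of dimension $g$ over $W$. It has coordinates $(t_u)_{u\in U}$ in which the $v$-th component of the logarithm is
$$
\sum_{m\ge1}\sum_{u\in U}\frac1m\bigl(\text{coefficient of }x^{mu-v}\text{ in }\tilde f^{\,m-1}\bigr)\,t_u^m.
$$
If $X$ is smooth, the $p$-typical Cartier module of the reduction of this formal group is $M(X)$.
\end{theorem}

\begin{theorem}\label{thm:cartier}
(Cartier; see \cite[\textsection27]{hazewinkel}.) Consider a commutative formal group law over a $\Z_{(p)}$-algebra $R$, and let $\gamma_u$ be the $p$-typical parts of its coordinate curves. Every $p$-typical curve is uniquely of the form $\sum_{i\ge0}\sum_uV^i[r_{i,u}]\gamma_u$ with $r_{i,u}\in R$. The resulting expressions for the $F\gamma_u$ are a complete set of relations for the module of $p$-typical curves over the Cartier ring of $R$.
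\end{theorem}

\begin{construction}\label{con:constants}
Applying Theorem \ref{thm:cartier} to the group law of Theorem \ref{thm:stienstra} gives matrices $c_s=c_s(f)\in M_g(W)$ with
\begin{equation}\label{eqn:structure}
F\gamma_u=\sum_{s\ge1}\sum_{v\in U}V^{s-1}[c_s(v,u)]\gamma_v.
\end{equation}
We set $c_s(0)=0$. The reductions $\bar c_s\in M_g(k)$ are the \emph{structure constants} of $f$. If $X$ is smooth, they give a presentation of $M(X)$, and $\bar c_1$ is the matrix of Frobenius on $M(X)/VM(X)=H^{n-1}(X,\mathcal O_X)$.
\end{construction}

\begin{lemma}\label{lem:recursion}
We have $c_1=\beta_1$. For $s\ge2$, the matrix $c_s-p^{1-s}\beta_s$ is a function of $\beta_1,\dots,\beta_{s-1}$.
\end{lemma}
\begin{proof}
Write the logarithm of a $p$-typical curve $\gamma$ as $\sum_jp^{-j}\ell_j(\gamma)t^{p^j}$. Then
$$
\ell_j(F\gamma)=\ell_{j+1}(\gamma),\qquad \ell_j(V\gamma)=p\,\ell_{j-1}(\gamma),\qquad \ell_j([a]\gamma)=a^{p^j}\ell_j(\gamma),
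$$
where $\ell_{-1}=0$. By Theorem \ref{thm:stienstra}, $\ell_j(\gamma_u)$ is the $u$-th column of $\beta_j$. Applying $\ell_{s-1}$ to \eqref{eqn:structure} gives Hazewinkel's recursion
$$
\beta_s=\sum_{j=1}^sp^{j-1}\beta_{s-j}\,c_j^{(p^{s-j})},
$$
where the powers are taken entrywise. This also holds for $f=0$. The last term is $p^{s-1}c_s$, so the lemma follows by induction.
\end{proof}

\subsection{\'Etale cohomology and the structure constants}

\begin{mydef}
For any $f\in S_d$, define a $\Z_p$-linear endomorphism of $W^U$ by
$$
\Theta_f=\sum_{s\ge1}p^{s-1}[\bar c_s]\,\sigma^s,
$$
where $[\bar c_s]$ is the entrywise Teichm\"uller lift. Let $A(f)$ be the cokernel of $1-\Theta_f$.
\end{mydef}

\begin{lemma}\label{lem:etale}
If $X$ is smooth, then $A(X)\simeq A(f)$.
\end{lemma}
\begin{proof}
Put $M=M(X)$, and let $\Cart$ be the Cartier ring of $k$. Since $\dim X=n-1$, we have $H^n(X,W_r\mathcal O_X)=0$ and $H^{n-1}(X,W_r\mathcal O_X)=M/V^rM$. The Artin--Schreier--Witt sequence therefore gives
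$$
H^n_{\et}(X,\Z/p^r)=N\otimes_{\Cart}M,\qquad N=\Cart/(V^r\Cart+(F-1)\Cart).
$$
The quotient $N$ is unchanged if we replace $\Cart$ by the Dieudonn\'e ring $\bigoplus_{i>0}V^iW\oplus\bigoplus_{i\ge0}F^iW$. Dividing this ring by the right ideal generated by $F-1$ identifies $F^ix$ with $x$ and $V^ix$ with $p^ix$. Hence $N=W/p^r$, with right action $x\cdot F=\sigma^{-1}(x)$ and $x\cdot V=p\sigma(x)$.

Now tensor $N$ with the presentation \eqref{eqn:structure}. The element $\sigma(x)\in N$ and the $u$-th relation give the relation
$$
x\gamma_u=\sum_{s,v}p^{s-1}[\bar c_s(v,u)]\sigma^s(x)\gamma_v.
$$
So $N\otimes_{\Cart}M=A(f)/p^r$, compatibly in $r$, and we pass to the limit.
\end{proof}

\begin{para}\label{para:dual}
Let $G$ be a finite abelian $p$-group and put $G_W=W\otimes_{\Z_p}G$. The trace pairing identifies $\Hom_{\Z_p}(W^U,G)$ with $G_W^U$, where $\phi=(\phi_u)$ corresponds to $x\mapsto\sum_u\Tr(x_u\phi_u)$. The transpose of $\Theta_f$ is the operator $T_f$ given by
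\begin{equation}\label{eqn:T}
(T_f\phi)_u=\sum_{s\ge1}p^{s-1}\sigma^{-s}\Bigl(\sum_v[\bar c_s(v,u)]\phi_v\Bigr).
\end{equation}
Thus $\Hom(A(f),G)$ is the set of fixed points of $T_f$.
\end{para}

\section{Character sums in the structure constants}\label{ch:sums}

Throughout this section we fix $s\ge1$ and put $D=(2s-1)(p-1)$. Note that $D\ge2$ except when $p=2$ and $s=1$.

\subsection{A family of monomials}

\begin{para}\label{para:weights}
We first choose powers $\mu_1,\dots,\mu_D$ of $p$. If $s=1$, take $p-1$ copies of $1$. If $s\ge2$, take $2p-1$ copies of $1$, then $2p-2$ copies of $p^j$ for each $0<j<s-1$, and finally $p-2$ copies of $p^{s-1}$. Number them so that $\mu_1=1$. Their sum is $p^s-1$. Whenever $\mu_i>1$, at least $p$ of them are equal to $\mu_i/p$.
\end{para}

\begin{lemma}\label{lem:monomials}
Assume $D\ge2$. There is $\delta>0$ such that the following holds for large $n$. Let $\omega\ge0$ be a vector of the form $p^su-v$ with $u,v\in U$. Then there are a set $\mathcal T$ with $|\mathcal T|\ge2^{\delta n}$, and pairwise distinct vectors $w_i(T)\in\N^{n+1}$ with $|w_i(T)|=d$, for $1\le i\le D$ and $T\in\mathcal T$, such that:
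\begin{enumerate}
\item[(a)] $\sum_i\mu_iw_i(T)=\omega$ for every $T$.
\item[(b)] The inequality $w_1(T)\le p^ju'-v'$ never holds with $j<s$ and $u',v'\in U$.
\item[(c)] If $\sum_im_iw_i(T_i)=p^su'-v'$ with integers $m_i\ge1$ and $u',v'\in U$, then $T_1=\dots=T_D$ and $m_i=\mu_i$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h\ge1$ be an integer, chosen below, and let $\mathcal T$ be the set of $h$-element subsets of $\{1,\dots,2h\}$. For each $T$ we construct the $D\times(n+1)$ matrix with rows $w_i(T)$, one column at a time. Condition (a) says that column $x$ must have $\mu$-weighted sum $\omega_x$. For all but at most $2e$ indices $x$ we have $\omega_x=p^s-1$, which is the weighted sum of a column of ones. We use four kinds of columns, in positions that do not depend on $T$.

\emph{First kind.} Take the indices with $\omega_x\ne p^s-1$, together with $e+1$ further indices. In these columns put $\omega_x$ in row $1$ and zero elsewhere.

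\emph{Second kind.} For each pair $(i,t)$ with $2\le i\le D$ and $1\le t\le2h$, reserve $2e+1$ columns. If $t\notin T$, fill them with ones. If $t\in T$, put $0$ in row $i$, put $1+\mu_i$ in row $1$, and put ones elsewhere.

\emph{Third kind.} These columns correct the row sums. Let $z_i$ be the sum of $(\text{entry}-1)$ in row $i$ over the columns defined so far. It does not depend on $T$, and $z_i=O(h)$. Moreover
$$
\sum_i\mu_iz_i=|\omega|-(p^s-1)(n+1)=(p^s-1)e.
$$
So $y=(e-z_i)_i$ lies in the lattice of $y\in\Z^D$ with $\sum\mu_iy_i=0$. Write $\epsilon_i$ for the standard basis of $\Z^D$. For $i\ne1$, put $\theta_i=\epsilon_i-\epsilon_1$ if $\mu_i=1$. If $\mu_i>1$, let $\theta_i$ be $\epsilon_i$ minus a sum of $p$ distinct vectors $\epsilon_j$ with $\mu_j=\mu_i/p$. By triangularity the $\theta_i$ are a basis of the lattice, so $y$ is a sum of $O(h)$ vectors $\pm\theta_i$. For each summand, use the column obtained by adding it to the column of ones. Its entries are nonnegative.

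\emph{Fourth kind.} Fill all remaining columns with ones.

The first three kinds use $O(h)$ columns. We may therefore take $h$ to be at least a fixed positive multiple of $n$, and $|\mathcal T|\ge2^h$. Every row sum is $n+1+e=d$, and (a) holds. The columns of the second kind show that the $w_i(T)$ are pairwise distinct.

For (b), note that $w_1(T)$ has $e+1$ coordinates equal to $p^s-1$. At one of these, $u'$ has coordinate $1$, and there the coordinate of $p^ju'-v'$ is at most $p^j-1$.

For (c), comparing degrees gives $\sum m_i=p^s-1$. Among the $2e+1$ columns reserved for $(i,t)$ there is one at which both $u'$ and $v'$ have coordinate $1$. In that column the equation reduces to
$$
m_i\cdot1_{T_i}(t)=m_1\mu_i\cdot1_{T_1}(t).
$$
As this holds for all $t$, we get $T_i=T_1$ and $m_i=m_1\mu_i$. Summing over $i$ gives $m_1=1$.
\end{proof}

\subsection{The main estimate}

\begin{mydef}
A function $\lambda\colon U\times U\to k$ is \emph{visible at level $s$} if there is a vector $\omega\ge0$ such that
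$$
\lambda_\omega:=\sum_{p^su-v=\omega}\lambda(v,u)\ne0.
$$
By \ref{para:free}, this holds whenever $\lambda(v,u)\ne0$ for some free $v$.
\end{mydef}

\begin{proposition}\label{prop:estimate}
In Situation \ref{sit:Z}, there is $\delta>0$ such that the following holds for large $n$. Let $\lambda$ be visible at level $s$, and let $\Psi(f)$ be any complex-valued function of $\beta_1,\dots,\beta_{s-1}$ with $|\Psi|\le1$. Then
$$
\Bigl|\E_Z\Bigl[\Psi(f)\,\psi\Bigl(\sum_{v,u}\lambda(v,u)\bar c_s(v,u)\Bigr)\Bigr]\Bigr|\le\exp(-2^{\delta n}).
$$
\end{proposition}
\begin{proof}
Let $\Xi(f)$ be the function being averaged, and suppose first that $D\ge2$. By orthogonality,
$$
\E_Z[\Xi]=\sum_L\E_\emptyset\bigl[\Xi(f)\psi(L(f))\bigr],
$$
where $L$ runs over the $q^{O(n)}$ linear forms on $S_d$ which vanish on $S_d(Z)$. It is enough to prove a bound of the stated shape for each term.

Choose $\omega$ with $\lambda_\omega\ne0$ and apply Lemma \ref{lem:monomials}. Write $a_{i,T}$ for the coefficient of $x^{w_i(T)}$ in $f$, and call $(a_{i,T})_{T\in\mathcal T}$ the \emph{$i$-th block}. Fix all coefficients outside the blocks. We claim that
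\begin{equation}\label{eqn:factor}
\Xi(f)\psi(L(f))=\psi\Bigl(\kappa\sum_{T}\prod_{i=1}^Da_{i,T}^{\mu_i}\Bigr)\prod_{i=1}^D\Psi_i,
\end{equation}
where $\kappa\in k^\times$, $|\Psi_i|\le1$, and $\Psi_i$ does not depend on the $i$-th block.

By Lemma \ref{lem:recursion}, $\Xi$ is the product of $\mathbf e\bigl(p^{-s}\sum[\lambda(v,u)]\beta_s(v,u)\bigr)$ with a function of $\beta_1,\dots,\beta_{s-1}$. By (b), these matrices do not depend on the first block, so the latter function can be put into $\Psi_1$. Each term of $L$ involves at most one block, so $\psi(L(f))$ can be distributed among the $\Psi_i$.

It remains to treat
$$
\beta_s(v,u)=\sum_m\frac{(p^s-1)!}{\prod_wm_w!}\prod_w[a_w]^{m_w},
$$
where $m$ runs over the families of nonnegative integers with $\sum m_ww=p^su-v$. Let $S(m)$ be the total of the base $p$ digits of all the $m_w$. By Legendre's formula, the multinomial coefficient has valuation $S(m)/(p-1)-s$. A term therefore affects our character only if $S(m)\le D$, and then it involves at most $D$ distinct coefficients $a_w$.

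Terms which miss a block go into the corresponding $\Psi_i$. A term with $S(m)\le D$ which meets every block involves exactly one coefficient from each block, and no others. By (a) and (c), these terms are the products $\prod_i[a_{i,T}]^{\mu_i}$, and they occur precisely when $p^su-v=\omega$. They all have the same multinomial coefficient, of valuation $D/(p-1)-s=s-1$. This proves \eqref{eqn:factor}, with $\kappa$ a nonzero multiple of $\lambda_\omega$.

Since $\mu_i$ is a power of $p$, the variables $b_{i,T}=a_{i,T}^{\mu_i}$ are independent and uniform in $k$. As in \cite{BNS}, apply the Cauchy--Schwarz inequality $D$ times. The $i$-th application removes the factors coming from $\Psi_i$ and doubles the $i$-th block. We find that the $2^D$-th power of the absolute value of the mean of \eqref{eqn:factor} is at most
$$
\E\,\psi\Bigl(\kappa\sum_T\prod_i(b_{i,T}-b'_{i,T})\Bigr)=\bigl(1-(1-q^{-1})^{D-1}\bigr)^{|\mathcal T|}.
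$$
The base is a constant less than $1$, and $|\mathcal T|$ grows exponentially in $n$. This proves the case $D\ge2$.

Suppose now that $p=2$ and $s=1$. Then $\Psi$ is constant, and $\sum\lambda(v,u)\bar c_1(v,u)$ is the nonzero linear form $\Lambda(f)=\sum_{\omega\ge0}\lambda_\omega a_\omega$. We show that $\Lambda$ is nonzero on $S_d(Z)$, so that the mean is exactly zero. We may assume that $Z$ is nonempty.

Choose at most $\deg Z$ of the variables which restrict to coordinates on the linear span of $Z$. Each other variable differs from a linear form in these by a linear form vanishing on the span. A form of degree $d$ which is divisible by a product of two such vanishing forms lies in $S_d(Z)$. So $S_d$ is spanned by $S_d(Z)$ together with the monomials involving at most $\deg Z+1$ variables. Each $x^\omega$ involves at least $n+1-e$ variables, so for large $n$ the form $\Lambda$ vanishes on all those monomials. It therefore cannot vanish on $S_d(Z)$.
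\end{proof}

\section{Sieving for smoothness}\label{ch:sieve}

In this section $d$ may be any function of $n$ with $d\ge n+1$, and $\Prob$ refers to a uniformly random element of $S_d$. We put $t=\lfloor(d-1)/p\rfloor$.

\subsection{Singular points of large degree}

\begin{para}
For a closed point $y\in\PP^n_k$, let $h_y(j)$ be the dimension of the image of $S_j$ in the fiber of $\mathcal O(j)$ at $y$. In a standard affine chart containing $y$, let $A\subset k(y)$ be the $k$-span of $1$ and the coordinates. Then $h_y(j)=\dim A^j$, where a product of subspaces means the span of the products of their elements.

We will use the following form of B\'ezout's theorem: a subset of $\PP^a$ cut out by any number of forms of degree at most $d$ has at most $d^a$ irreducible components. Indeed, the sum of $\deg(Y)\,d^{\dim Y}$ over the components $Y$ does not increase when an equation is added.
\end{para}

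\begin{lemma}\label{lem:kneser}
If $t\ge1$ and $h_y(t)<\deg y$, then $h_y(1)\ge2$ and $h_y(t)\ge\frac{t+1}2\,h_y(1)$.
\end{lemma}
\begin{proof}
For a nonzero subspace $B\subset k(y)$, let $\Stab(B)$ be the subfield of elements $z$ with $zB\subset B$. The theorem of Hou, Leung and Xiang (\cite{HLX}) states that nonzero subspaces of a finite separable field extension satisfy
$$
\dim BB'\ge\dim B+\dim B'-\dim\Stab(BB').
$$
Put $K=\Stab(A^t)$ and $B=KA$. Then $B^t=A^t$, and $\Stab(B^j)=K$ for $1\le j\le t$. Hence
$$
\dim A^t\ge t\dim B-(t-1)\dim K.
$$
Now $K\subset A^t\ne k(y)$, while $A$ generates the field $k(y)$. So $A\not\subset K$. This gives both $\dim A\ge2$ and $\dim B\ge2\dim K$, and the result follows.
\end{proof}

\begin{proposition}\label{prop:tail}
For fixed $R\ge1$, the probability that $f$ is singular at some closed point of degree greater than $R$ is at most $2q^{-R}+o(1)$.
\end{proposition}
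\begin{proof}
Put $H=t\sqrt n$. Every closed point belongs to at least one of the following three classes.

\emph{Class 1: $h_y(t)=\deg y$.} Work in an affine chart with coordinates $x_1,\dots,x_n$, and consider the polynomials
\begin{equation}\label{eqn:poonen}
g_0^p+x_1g_1^p+\dots+x_ng_n^p,\qquad\deg g_i\le t.
\end{equation}
They have degree at most $d$, and the $i$-th partial derivative is $g_i^p$. So they realize every first-order jet at $y$, and $f$ is singular at $y$ with probability $q^{-(n+1)\deg y}$. There are at most $2q^{nm}$ points of degree $m$. The points of class 1 and degree greater than $R$ therefore contribute at most $\sum_{m>R}2q^{-m}\le2q^{-R}$.

\emph{Class 2: $h_y(t)\ge H$.} Here we follow Poonen's decoupling argument. In an affine chart, generate $f$ as the sum of a uniformly random polynomial $f_0$ of degree at most $d$ and a polynomial \eqref{eqn:poonen}, with all $g_i$ independent and uniform. Reveal $f_0,g_1,\dots,g_n,g_0$ in this order. The common zero set $Y_i$ of $\partial_1f,\dots,\partial_if$ depends only on $f_0,g_1,\dots,g_i$. Call a component of $Y_i$ \emph{relevant} if it contains a point of class 2.

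At a given point of class 2, the polynomial $\partial_{i+1}f=\partial_{i+1}f_0+g_{i+1}^p$ vanishes with conditional probability at most $q^{-H}$. So, except with probability $d^nq^{-H}$, it vanishes identically on no relevant component of $Y_i$. If this happens for every $i<n$, the relevant components of $Y_n$ are points. There are at most $d^n$ of them, and the choice of $g_0$ makes $f$ vanish at each with probability at most $q^{-H}$. Summing over the charts, class 2 contributes at most $(n+1)^2d^nq^{-H}$. This tends to $0$ because $\sqrt n\log d=o(t)$.

\emph{Class 3: $h_y(t)<\min(H,\deg y)$.} By Lemma \ref{lem:kneser}, we have $h_y(t)>t$ and $h_y(1)<2\sqrt n$. So $y$ lies in a $k$-rational linear subspace $\Lambda$ of dimension $a=\lfloor2\sqrt n\rfloor$. There are at most $q^{(a+1)(n+1)}$ such subspaces. Fix one, and change coordinates so that it is given by $x_{a+1}=\dots=x_n=0$. The $n-a$ restrictions $\partial_jf|_\Lambda$ with $j>a$ are independent uniform forms of degree $d-1$. Reveal them one at a time, and now call a component of the current common zero set relevant if it contains a point of class 3.

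Say that a step \emph{fails} if the new form vanishes on some relevant component. Since $h_y(d-1)>t$ for points of class 3, each step fails with conditional probability at most $d^aq^{-t}$. For large $n$ this is at most $q^{-t/2}$. A step which does not fail lowers the largest dimension of a relevant component. So a point of class 3 can survive only if at least $n-2a$ steps fail. Class 3 therefore contributes at most
$$
q^{(a+1)(n+1)}\cdot2^n\cdot q^{-t(n-2a)/2},
$$
which tends to $0$ because $a=O(\sqrt n)$ and $t\ge n/p-1$.
\end{proof}

\subsection{Conditioning on smoothness}

\begin{proposition}\label{prop:sieve}
The probability that $f$ defines a smooth hypersurface tends to $\eta_\infty$. Suppose moreover that $\mathcal E_n\subset S_d$ and $\theta_n\in[0,1]$ satisfy $\Prob_Z(\mathcal E_n)=\theta_n+o(1)$ for every sequence $Z$ as in Situation \ref{sit:Z}. Then
$$
\Prob(f\in\mathcal E_n\mid f\text{ is smooth})=\theta_n+o(1).
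$$
\end{proposition}
\begin{proof}
Since the hypothesis holds for every sequence, its error term is uniform over all $Z$ of degree less than a given bound. Fix $R$, and let $\nu(f)$ be the number of singular points of $f$ of degree at most $R$. Put $\pi_y=q^{-(n+1)\deg y}$. Let $\Sigma_j$ be the $j$-th elementary symmetric function of the $\pi_y$ with $\deg y\le R$. We have $\Sigma_1\le2$, and hence $\Sigma_j\le2^j/j!$.

Summing the hypothesis over the $j$-element sets $Z$ of such points gives, for each fixed $j$,
$$
\E\Bigl[1_{\mathcal E_n}\binom{\nu}{j}\Bigr]=\theta_n\Sigma_j+o(1).
$$
The Bonferroni inequalities and the bound on $\Sigma_j$ now yield
$$
\Prob(f\in\mathcal E_n,\ \nu=0)=\theta_n\prod_{\deg y\le R}(1-\pi_y)+o(1).
$$
The product over all closed points is $\zeta_{\PP^n}(n+1)^{-1}=\eta_{n+1}$, and it differs from the displayed product by at most $2q^{-R}$. By Proposition \ref{prop:tail}, replacing the condition $\nu=0$ by smoothness changes the left side by at most $2q^{-R}+o(1)$. Letting $R\to\infty$, we obtain
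$$
\Prob(f\in\mathcal E_n,\ f\text{ is smooth})=\theta_n\eta_\infty+o(1).
$$
The case $\mathcal E_n=S_d$ is the first assertion, and dividing by it gives the second.
\end{proof}

\section{Proofs of main results}\label{ch:main}

We return to $d=n+1+e$ with $e$ fixed. By Proposition \ref{prop:sieve} and Lemma \ref{lem:etale}, it is enough to prove each limit law for $f$ uniform in $S_d(Z)$, with $A(f)$ in place of $A(X)$ and the corank of $\bar c_1$ in place of $a(X)$. We work in Situation \ref{sit:Z} from now on. Since $g$ grows polynomially in $n$, the bound of Proposition \ref{prop:estimate} still tends to $0$ after multiplication by $\exp(O(g^2))$.

\subsection{Equidistribution of the formal group}\label{sec:equi}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
A nontrivial character of $M_g(k)^r$ is given by functions $\lambda_1,\dots,\lambda_r\colon U\times U\to k$, not all zero. Let $s$ be the largest index with $\lambda_s\ne0$. Since $e<p$, every element of $U$ is free, so $\lambda_s$ is visible at level $s$. By Lemma \ref{lem:recursion}, the matrices $\bar c_1,\dots,\bar c_{s-1}$ are functions of $\beta_1,\dots,\beta_{s-1}$. Proposition \ref{prop:estimate} therefore bounds the mean of this character.

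By Fourier inversion, each value of $(\bar c_1,\dots,\bar c_r)$ has probability $(1+o(1))q^{-rg^2}$, uniformly in the value. Now apply Proposition \ref{prop:sieve} to the preimages of an arbitrary sequence of subsets of $M_g(k)^r$. This gives convergence in total variation.
\end{proof}

\begin{remark}\label{rmk:sharp}
If $e\ge p$, choose $u,v\in U$ with $u_0=1$ and $v_0=e+1$. Then $pu-v$ has a negative coordinate, so $\bar c_1(v,u)=0$ for every $f$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:heights}]
For (1), let $N_m$ be the number of nilpotent $\sigma$-linear endomorphisms of $k^m$. By the Fitting decomposition, a uniform $\sigma$-linear endomorphism of $k^g$ has nilpotent part of dimension $m$ with probability $\eta_gN_m/|\GL_m(k)|$. These probabilities sum to $1$ for every $g$. Hence, for $m\ge1$,
$$
N_m/|\GL_m(k)|=\eta_m^{-1}-\eta_{m-1}^{-1}=q^{-m}\eta_m^{-1},
$$
and the two ends of this formula also agree for $m=0$. Now let $g\to\infty$.

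For (2), we have $g=1$ and $p\gamma=VF\gamma=\sum_sV^s[\bar c_s]\gamma$. So the height is the least $s$ with $\bar c_s\ne0$, and we apply Theorem \ref{thm:equi} with $r=h$.
\end{proof}

\subsection{The Cartier operator and the $a$-number}\label{sec:a}

\begin{para}\label{para:C}
From now on $e\ge1$ is arbitrary. Identify $\phi\in k^U$ with the form $\sum\phi_vx^{v-\one}\in S_e$. For $G=\F_p$, the operator \eqref{eqn:T} becomes the $\sigma^{-1}$-linear map $C\colon S_e\to S_e$ given by
$$
(C\phi)_u=\Bigl(\sum_v\bar c_1(v,u)\phi_v\Bigr)^{1/p}.
$$
The dimension of its kernel is the corank of $\bar c_1$.

Every $\phi\in S_e$ is uniquely a sum $\sum_\tau h_\tau^px^\tau$, where $0\le\tau\le(p-1)\one$ and $|\tau|=e-pj$ for some $j\ge0$, and $h_\tau\in S_j$. We call $j$ the \emph{depth} of $\tau$. Let $b_\tau\in S_{e-j}$ be the form whose coefficient of $x^\alpha$ is the $p$-th root of the coefficient of $x^{p\alpha+(p-1)\one-\tau}$ in $f^{p-1}$. This last exponent vector is nonnegative exactly when $\alpha\ge0$. Since $c_1=\beta_1$, it follows that
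\begin{equation}\label{eqn:C}
C\Bigl(\sum_\tau h_\tau^px^\tau\Bigr)=\sum_\tau h_\tau b_\tau.
\end{equation}

The coefficients of the $b_\tau$ are $p$-th roots of entries $\bar c_1(v,u)$ whose vectors $pu-v$ are nonnegative and pairwise distinct. By Proposition \ref{prop:estimate} with $s=1$ and Fourier inversion, every value of $(b_\tau)_\tau$ has $1+o(1)$ times its uniform probability, uniformly in the value. In estimating the mean of a nonnegative function of $C$, we may therefore treat the $b_\tau$ as independent and uniform. We do so for the rest of this subsection.
\end{para}

\begin{para}
Let $B\subset S_e$ be the span of the monomials $x^{v-\one}$ with $v$ not free. Equivalently, $B$ consists of the forms with $h_\tau=0$ for all $\tau$ of depth $0$. The \emph{depth} of a nonzero tuple $\phi\in B^m$ is the least depth of a $\tau$ for which some member has $h_\tau\ne0$. It lies between $1$ and $e/p$. In particular it is less than $e/2$ unless $p=2$ and $e$ is even. Put
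$$
\pi(\phi)=\max_{\phi'\in S_e^m}\Prob(C\phi=\phi').
$$
\end{para}

\begin{lemma}\label{lem:union}
For fixed $m\ge1$, the sum of $\pi(\phi)$ over all nonzero $\phi\in B^m$ of depth less than $e/2$ tends to $0$.
\end{lemma}
\begin{proof}
Suppose $\phi$ has depth $j$. For each member of $\phi$, consider the subspace of $S_j$ spanned by its $h_\tau$ of depth $j$. Let $H$ be the largest of these subspaces in dimension, and put $\rho=\dim H\ge1$. For the corresponding member, the depth $j$ part of the right side of \eqref{eqn:C} is uniform in $H\cdot S_{e-j}$ and independent of the rest.

For any monomial order, $H$ has $\rho$ distinct leading monomials. A monomial of degree $e$ has at most $2^e$ monomial divisors. Hence
$$
\dim(H\cdot S_{e-j})\ge2^{-e}\rho\dim S_{e-j},
$$
and $\pi(\phi)\le q^{-c\rho n^{e-j}}$ for a constant $c>0$.

Next we count the tuples with given $j$ and $\rho$. The depth $j$ part of a member is a matrix of rank at most $\rho$, with $O(n^j)$ rows and $O(n^{e-pj})$ columns. There are $q^{O(\rho(n^j+n^{e-pj}))}$ such matrices. The parts of depth $j'>j$ lie in spaces of dimension $O(n^{e-(p-1)j'})$. Since $1\le j<e/2$, all three exponents of $n$ are at most $e-j-1$. The sum is therefore at most
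$$
\sum_{1\le j<e/2}\ \sum_{\rho\ge1}q^{-\rho(cn^{e-j}-O(n^{e-j-1}))},
$$
which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:a}]
With probability $1-o(1)$, the map $C$ is injective on $B$. For elements of depth less than $e/2$ this follows from Lemma \ref{lem:union}. Other elements occur only when $p=2$ and $e$ is even, and they are the squares $h^2$. Here $C(h^2)=hb_0$, and $b_0\in S_{e/2}$ is nonzero with probability $1-o(1)$.

Condition on the $b_\tau$ of positive depth, which determine $C|_B$, and assume that $C|_B$ is injective. Then $\ker C$ is isomorphic to the kernel of the induced map $S_e/B\to S_e/C(B)$. The $b_\tau$ of depth $0$ make this a uniformly random semilinear map. Its source and target have the same dimension $g_0\ge\binom{n+1}{e}$, which tends to infinity. A uniform $g_0\times g_0$ matrix has corank $m$ with probability
$$
q^{-m^2}\frac{\eta_{g_0}^2}{\eta_m^2\,\eta_{g_0-m}},
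$$
and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:stable}
Assume that $p$ is odd or $e$ is odd, and fix $m$. The expected number of $m$-dimensional $C$-stable subspaces $P\subset S_e$ with $P\cap B\ne0$ tends to $0$.
\end{corollary}
\begin{proof}
Let $m_0=\dim(P\cap B)\ge1$. Choose a basis $\phi_1,\dots,\phi_m$ of $P$ whose first $m_0$ members lie in $B$. The other members are then linearly independent modulo $B$. There are $q^{m^2}$ possibilities for the matrix of $C$ in this basis, and each prescribes all of the $C\phi_i$.

Given the $b_\tau$ of positive depth, the vectors $C\phi_i$ with $i>m_0$ are independent and uniform in $S_e$. So each prescription holds with probability at most $\pi(\phi_1,\dots,\phi_{m_0})\,q^{-g(m-m_0)}$. There are at most $q^{g(m-m_0)}$ choices for the last $m-m_0$ basis vectors, and we conclude by Lemma \ref{lem:union}.
\end{proof}

\subsection{The Cohen--Lenstra law}\label{sec:CL}

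We use Wood's method of moments, including her device of separating the surjections that are spread over many coordinates from the rest.

\begin{theorem}\label{thm:wood}
(\cite[Theorem 3.1]{wood}) Let $A_n$ be random finitely generated $\Z_p$-modules such that $\E\,|\Sur(A_n,G)|\to1$ for every finite abelian $p$-group $G$. Then $\Prob(A_n\simeq G)\to\mu_p(G)$ for every such $G$.
\end{theorem}

The cited result concerns $A_n/p^r$. To obtain the form above, take $r$ with $p^{r-1}G=0$.

\begin{mydef}
In the notation of \ref{para:dual}, we call $\phi\in G_W^U$ \emph{good} if the $\phi_v$ with $v$ free generate $G_W$ as a $W$-module.
\end{mydef}

A good $\phi$ defines a surjection $W^U\to G$. By Nakayama's lemma, $\phi$ is good if and only if its image in $(G/pG)_W^U$ is good.

\begin{lemma}\label{lem:good}
The expected number of good fixed points of $T_f$ tends to $1$.
\end{lemma}
\begin{proof}
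Fix a good $\phi$ and a nontrivial character $\chi=\prod_u\chi_u$ of $G_W^U$. Let $s$ be the largest integer such that $\chi$ is nontrivial on $p^{s-1}G_W^U$; it is bounded in terms of $G$. In \eqref{eqn:T}, the terms of index greater than $s$ do not affect $\chi(T_f\phi)$, and the terms of index less than $s$ depend only on $\beta_1,\dots,\beta_{s-1}$.

As $\chi$ is trivial on $p^sG_W^U$, the function
$$
a\longmapsto\chi_u\bigl(p^{s-1}\sigma^{-s}([a]\phi_v)\bigr)
$$
is a character of $k$. Write it as $\psi(\lambda(v,u)a)$. Since $\phi$ is good, we have $\lambda(v,u)\ne0$ for some $u$ and some free $v$. So $\lambda$ is visible at level $s$, and Proposition \ref{prop:estimate} bounds $\E_Z[\chi(T_f\phi)]$. By Fourier inversion,
$$
\Prob_Z(T_f\phi=\phi)=(1+o(1))\,|G_W|^{-g},
$$
uniformly in good $\phi$. The number of free $v$ tends to infinity, so the number of good $\phi$ is $(1-o(1))|G_W|^g$.
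\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CL}]
Assume first that $p$ is odd or $e$ is odd. By Theorem \ref{thm:wood} and Lemma \ref{lem:good}, it suffices to show that the expected number of surjections $A(f)\to G$ which are not good tends to $0$.

Consider $G=\F_p^m$. A surjection is then an $m$-tuple of fixed vectors of $C$ which are linearly independent over $\F_p$. By semilinearity they are linearly independent over $k$, so they span a $C$-stable subspace $P$ of dimension $m$. The tuple fails to be good exactly when $P\cap B\ne0$. Each $P$ arises from at most $q^{m^2}$ tuples, so Corollary \ref{cor:stable} settles this case. In particular, if $\rho(f)=\dim_{\F_p}A(f)/p$, then
$$
\E_Z\bigl[p^{m\rho(f)}\bigr]=\sum_{H\subset\F_p^m}\E_Z|\Sur(A(f),H)|=O(1)
$$
for each fixed $m$.

Now let $G$ be arbitrary, and let $\mathcal B$ be the event that some surjection $A(f)\to G/pG$ is not good. We have just shown that $\Prob_Z(\mathcal B)\to0$. Outside $\mathcal B$, every surjection onto $G$ is good. There are never more than $|G|^{\rho(f)}$ homomorphisms $A(f)\to G$. So the expected number of surjections which are not good is at most
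$$
\E_Z\bigl[|G|^{\rho(f)}1_{\mathcal B}\bigr]\le\E_Z\bigl[|G|^{2\rho(f)}\bigr]^{1/2}\,\Prob_Z(\mathcal B)^{1/2},
$$
which tends to $0$.

Finally, suppose that $p=2$ and $e$ is even. By \eqref{eqn:C} we have $C(b_0^2)=b_0^2$. By \ref{para:C}, the form $b_0\in S_{e/2}$ is nonzero with probability $1-o(1)$. In that event $b_0^2$ defines a nonzero homomorphism $A(f)\to\F_2$.
\end{proof}

\end{document}
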